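\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Hw}{\mathcal{H}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\left\langle #1,#2\right\rangle}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{nb}{Remark}

\title{Critical well-posedness and scattering for Davey--Stewartson systems with hyperbolic mean flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Davey--Stewartson systems whose mean flow solves a wave equation in the two space variables. Their nonlinearity loses a derivative, and the existing well-posedness theory requires regular or localized data. We prove local well-posedness for arbitrary data in the scale-invariant space $L^2(\R^2)$, together with global existence and scattering for small data. This covers every elliptic-hyperbolic system, and every hyperbolic-hyperbolic system whose two operators have different characteristics. For the integrable DS-I equation, with either sign, all $L^2$ solutions are global and scatter. The space-time estimates come from Hilbert-valued forms of classical bounds for free waves, which we rederive from a frequency-restricted estimate in the sense of Correia, Oliveira and Silva.
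\end{abstract}

\section{Introduction}

\subsection{The problem and its background}

The Davey--Stewartson systems describe a packet of surface water waves coupled to the mean flow that it generates \cite{DS,DR}. For $z=(z_1,z_2)\in\R^2$ they read
\begin{equation}\label{DS}\tag{DS}
i\partial_tu+\delta\,\partial_{z_1}^2u+\partial_{z_2}^2u=b_1|u|^2u+b_2\,u\,\partial_{z_1}\varphi,\qquad
\partial_{z_1}^2\varphi+m\,\partial_{z_2}^2\varphi=\partial_{z_1}|u|^2,
\end{equation}
with real parameters and $\delta m\neq0$. The $L^2$ norm of $u$ is conserved, and it is invariant under the scaling $u\mapsto\lambda u(\lambda^2t,\lambda z)$.

When $m>0$, the map $|u|^2\mapsto\partial_{z_1}\varphi$ is a singular integral operator of order zero. Ghidaglia and Saut \cite{GS} showed in 1990 that the problem is then locally well-posed in $L^2$, and globally so for small data. When $m<0$, as happens under strong surface tension, the same map loses one derivative and produces no decay along the characteristics. To our knowledge, no well-posedness theory in $L^2$, or in $H^1$, has been available for these systems; see \cite{KS} for a survey. The purpose of this paper is to provide one.

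We assume throughout that
\begin{equation}\label{hyp}
m<0,\qquad \delta\ne0,\qquad \delta m\neq1.
\end{equation}
The last condition says that $P=\delta\partial_{z_1}^2+\partial_{z_2}^2$ and the operator acting on $\varphi$ have different characteristics. It is automatic in the elliptic-hyperbolic case $\delta>0$, which is the one that arises for water waves.

Put $\partial_\pm=\partial_{z_1}\pm\sqrt{-m}\,\partial_{z_2}$. Under the usual radiation condition, $\varphi=\frac12(\partial_+^{-1}+\partial_-^{-1})|u|^2$, where $\partial_\pm^{-1}$ integrates along the characteristics from a prescribed end. Thus
$$
\partial_{z_1}\varphi=\tfrac12|u|^2+\tfrac14\left(\partial_-\partial_+^{-1}+\partial_+\partial_-^{-1}\right)|u|^2 .
$$
Let $x_1,x_2$ be nonzero linear functions annihilated by $\partial_+,\partial_-$, respectively. By \eqref{hyp}, they are not null for the symbol of $P$. After normalization, each can be completed to linear coordinates $(x_j,y_j)$ in which
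$$
P=\epsilon_j\partial_{x_j}^2+\epsilon_j'\partial_{y_j}^2,\qquad \epsilon_j,\epsilon_j'\in\{\pm1\},
$$
and in which the prescribed end is $y_j=-\infty$. The vector fields $\partial_{y_1},\partial_{y_2}$ are parallel to $\partial_+,\partial_-$. With $\partial_{y}^{-1}=\int_{-\infty}^{y}$ and real constants $c_0,c_1,c_2$, the system becomes
\begin{equation}\label{eq}
i\partial_tu+Pu=\K(|u|^2)\,u,\quad u(0)=u_0,\qquad \K=c_0+\sum_{j=1}^2c_j\,\partial_{x_j}\partial_{y_j}^{-1}.
\end{equation}

\subsection{Statement of the results}

If $u(t)\in H^2$, then $\K(|u|^2)$ is bounded and \eqref{eq} has its usual meaning. At the $L^2$ level, a solution is a function that is carried by the linear flow of its own potential; see Definition \ref{def:sol}. The definition involves a space of densities $\Y\subset L^2(\R^2)$, introduced in Section \ref{sec:mean}.

\begin{thm}\label{thm:local}
Assume \eqref{hyp}. For every $u_0\in L^2(\R^2)$, equation \eqref{eq} has a unique maximal solution $u\in C((T_-,T_+);L^2)$, and the following hold.
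\begin{enumerate}
\item The $L^2$ norm is conserved. If $T_+<\infty$, then $|u|^2\notin L^2((0,T_+);\Y)$, and similarly for $T_-$.
\item For each compact interval $I\subset(T_-,T_+)$, the map $u_0\mapsto(u,|u|^2)$ is real-analytic from a neighborhood of $u_0$ in $L^2$ to $C(I;L^2)\times L^2(I;\Y)$.
\item If $u_0\in H^n$ for an integer $n\ge1$, then $u\in C(I;H^n)$, with continuous dependence on $u_0\in H^n$. For $n\geq2$, $u$ is the only solution in $C((T_-,T_+);H^2)$ in the usual sense.
\end{enumerate}
\end{thm}

In particular, the $L^2$ flow is the unique continuous extension of the classical one. For $m<0$, Linares and Ponce \cite{LP} proved local well-posedness for small data in weighted Sobolev spaces, and Hayashi and Saut \cite{HS} treated analytic data. For elliptic-hyperbolic systems, local well-posedness in $H^s$ with small $L^2$ norm is due to Chihara \cite{Ch} for large $s$ and to Hayashi and Hirata \cite{HH2} for $s=5/2$. Hayashi \cite{H} removed the smallness for data in $H^s\cap\langle z\rangle^{-s}L^2$, $s>1$. Theorem \ref{thm:local} requires no regularity, decay or smallness.

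\begin{thm}\label{thm:small}
Assume \eqref{hyp}. There is $\varepsilon_0>0$ such that, if $\|u_0\|_{L^2}<\varepsilon_0$, the solution is global and $\||u|^2\|_{L^2(\R;\Y)}\lesssim\|u_0\|_{L^2}^2$. Moreover, there are $u_\pm\in L^2$ with
\begin{equation}\label{scat}
\lim_{t\to\pm\infty}\|u(t)-e^{itP}u_\pm\|_{L^2}=0 .
\end{equation}
\end{thm}

Global existence and asymptotics were known for data that are small in weighted or analytic norms \cite{HS,HH1,Ch}. Some restriction is needed in Theorem \ref{thm:small}, since \eqref{eq} includes the focusing cubic Schr\"odinger equation.

\medskip

Our third result concerns the integrable member of the family,
\begin{equation}\label{DSI}\tag{DS-I}
i\partial_tu+\Delta u+2\sigma\,u\left(\partial_x\partial_y^{-1}+\partial_y\partial_x^{-1}\right)|u|^2=0,\qquad\sigma=\pm1 .
\end{equation}

\begin{thm}\label{thm:DSI}
For either sign $\sigma$ and every $u_0\in L^2(\R^2)$, the solution of \eqref{DSI} is global, satisfies $|u|^2\in L^2(\R;\Y)$, and scatters in the sense of \eqref{scat}.
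\end{thm}

The corresponding theorem for the defocusing DS-II equation was proved by Nachman, Regev and Tataru \cite{NRT}. Equation \eqref{DSI} was integrated by inverse scattering in \cite{NP,FSa,FSu}. The transform used in Section \ref{sec:DSI}, including its invertibility on $L^2$, goes back to Nizhnik \cite{N}, and we prove the properties that we need for completeness. What we add is the global space-time bound, scattering for all $L^2$ data, and the identification with the solutions of Theorem \ref{thm:local}.

\begin{nb}
We do not treat the case $\delta m=1$. There, dilating the two characteristic directions by $\lambda$ and $\lambda^{-1}$ preserves $P$ and the $L^2$ norm but multiplies one term of $\K$ by $\lambda^2$. Nor do we treat nonzero boundary values of $\varphi$ at infinity, which give rise to the dromions of \cite{FSa}.
\end{nb}

\subsection{Method of proof}

Correia, Oliveira and Silva \cite{COS} reduce multilinear space-time estimates, by Schur's test, to \emph{frequency-restricted estimates}
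\begin{equation}\label{FRE}
\sup\int\M\,\one_{|\Phi-\alpha|<M}\lesssim M^\beta .
\end{equation}
Here $\M$ is the multiplier and $\Phi$ is the resonance function. One group of frequencies is frozen and the other is integrated, the groups being chosen, when possible, so that $\Phi$ is nonstationary. They work with $\beta<1$ and $M>1$, which gives subcritical results locally in time, and they point out that scaling corresponds to $\beta=1$.

We use classical global and scale-invariant bounds for free waves, which Section 2 rederives from \eqref{FRE} with $\beta=1$ and $M\to0$. The waves may take values in a Hilbert space, and this is how we treat the variable $y_j$. Three further steps lead from free waves to \eqref{eq}.

\begin{itemize}
\item The operator $\partial_y^{-1}$ calls for an $L^1_y$ norm of $f\bar g$, while these bounds control a Hilbert norm of $f\otimes\bar g$. A difference of two such tensors has rank at most two, and on it the second norm controls the first. This recovers the lost derivative, one half on each pair of waves.
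\item We regard $V=\K(|u|^2)$ as the unknown, as is done for Hartree equations in \cite{LS}. The first Duhamel iterate of the linear equation with potential $V$ can be written through a transformation operator of the type used in \cite{ZS}. The formula involves free waves only, so the same estimates apply to it.
\item The first two terms of the Dyson series on an interval $J$ are then bounded by $\omega(J)^{1/2}$ and $\omega(J)$, where $\omega$ is an additive function of $J$. By the basic principle of rough path theory \cite{Ly} (see \cite{Gu} for its use in dispersive equations), this controls the whole propagator.
\end{itemize}

For large data, the linearization of the fixed point map need not become small on short time intervals. We invert it by a weighted energy estimate in the manner of Doi \cite{Doi}; related weights and gauges appear in \cite{Ch,H}.

\begin{nb}
In one dimension, Hadama \cite{Ha} obtained a small-data $L^2$ theory for the intermediate and Calogero--Moser Schr\"odinger equations, which also have nonlocal derivative nonlinearities. As far as we know, it too rests on linear equations with rough potentials. We claim no novelty for the scalar one-dimensional analogue of Sections \ref{sec:duh} and \ref{sec:prop}.
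\end{nb}

Section 2 contains the frequency-restricted estimate and its consequences for free waves. Section 3 proves the estimates for the mean flow, the Duhamel term, the propagator and the linearized problem. The theorems are proved in Section 4.

\medskip
\noindent\textbf{Notation.} Integrals on $\R^2$ refer to $dx_j\,dy_j$, which is the same multiple of $dz$ for $j=1,2$. We write $\ip fg=\int f\bar g$ and $D=-i\nabla$, and the Fourier transform is unitary. The Schwartz class is $\Sc$, and $C_b^\infty$ consists of the functions that are bounded with all their derivatives. Constants may depend on the equation; any other dependence is shown by a subscript. For a function $h$ on $\R$ with values in a normed space,
$$
[h]^2=\iint\frac{\|h(x+r)-h(x)\|^2}{r^2}\,dx\,dr .
$$
For Hilbert-valued $h\in L^2$, $[h]$ is a constant multiple of $\||D|^{1/2}h\|_{L^2}$. We use Hardy's inequality in the form $\int_\R|\int_0^rh|^2r^{-2}dr\le4\int_\R|h|^2$.

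\section{Reduction of global estimates to a frequency-restricted estimate}

Let $d\in\{1,2\}$, and let $q$ be a nondegenerate real quadratic form on $\R^d$, of any signature, with polarization $q(\cdot,\cdot)$. Let $H$ be an $L^2$ space in some auxiliary variables. A \emph{$q$-wave} is a function
$$
F(t)=\Lambda(t)e^{-itq(D)}F_0,\qquad F_0\in L^2(\R^d;H),
$$
where $\Lambda(t)$ is a unitary group on $H$. For two $q$-waves, $F\otimes\bar G$ is their product at the same point of $\R\times\R^d$, with independent auxiliary variables. We parametrize four interacting frequencies by
$$
\xi_1=\xi,\quad\xi_2=\xi+k,\quad\xi_3=\xi+k+l,\quad\xi_4=\xi+l,
$$
so that the resonance function is $\Phi=q(\xi_1)-q(\xi_2)+q(\xi_3)-q(\xi_4)=2q(k,l)$.

The next lemma is the version of \cite[Lemma 2]{COS} for free waves at $\beta=1$.

\begin{lem}\label{lem:schur}
Let $\M(k)=\M_1(k,l)+\M_2(k,l)$ be locally bounded, with $\M_1,\M_2\ge0$. Suppose that
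\begin{equation}\label{fre}
\sup_k\int\M_1\one_{|\Phi|<M}\,dl+\sup_l\int\M_2\one_{|\Phi|<M}\,dk\lesssim M\qquad\text{for all }M>0 .
\end{equation}
Then all $q$-waves satisfy $\|\M(D)^{1/2}(F\otimes\bar G)\|_{L^2(\R\times\R^d)}\lesssim\|F_0\|_{L^2}\|G_0\|_{L^2}$.
\end{lem}

\begin{proof}
The groups $\Lambda$ do not affect the norms. By Fatou's lemma we may assume that $\hat F_0,\hat G_0$ are bounded and compactly supported. Put $f_1=f_4=\|\hat G_0\|$ and $f_2=f_3=\|\hat F_0\|$. Take $0\le\psi\in\Sc(\R)$ with $\psi(0)=1$ and $\hat\psi$ supported in $(-1,1)$. Expanding the square and integrating in time,
$$
\int\psi(Mt)\|\M(D)^{1/2}(F\otimes\bar G)(t)\|_{L^2}^2\,dt\lesssim\frac1M\int\M\,\one_{|\Phi|<M}\prod_{n=1}^4f_n(\xi_n)\,d\xi\,dk\,dl .
$$
The contribution of $\M_1$ to the last integral is at most
$$
\Big(\int\M_1\one_{|\Phi|<M}f_1(\xi_1)^2f_2(\xi_2)^2\Big)^{1/2}\Big(\int\M_1\one_{|\Phi|<M}f_3(\xi_3)^2f_4(\xi_4)^2\Big)^{1/2}.
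$$
Freezing either $(\xi_1,\xi_2)$ or $(\xi_3,\xi_4)$ fixes $k$ and leaves an integral in $l$. By \eqref{fre}, the product is $\lesssim M\prod\|f_n\|_{L^2}$. For $\M_2$ we use the pairs $(\xi_1,\xi_4)$ and $(\xi_2,\xi_3)$, each of which fixes $l$. Now let $M\to0$.
\end{proof}

\begin{lem}\label{lem:fre}
Estimate \eqref{fre} holds for $\M=|k|^{2-d}$, with $\M_1=\M\one_{|l|\le|k|}$ and $\M_2=\M\one_{|k|<|l|}$.
\end{lem}

\begin{proof}
For fixed $k\ne0$, $\Phi$ is linear in $l$ and $|\nabla_l\Phi|\sim|k|$. So $\{|\Phi|<M\}$ is a slab of width $\sim M/|k|$, and it meets $\{|l|\le|k|\}$ in a set of measure $\lesssim M|k|^{d-2}$. The second integral is symmetric to the first, because $\M_2\le|l|^{2-d}\one_{|k|\le|l|}$.
\end{proof}

\begin{prop}\label{prop:free}
Let $F,G$ be $q$-waves. If $d=2$, then
\begin{equation}\label{L4}
\|F\|_{L^4(\R\times\R^2;H)}\lesssim\|F_0\|_{L^2}.
\end{equation}
If $d=1$, then
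\begin{equation}\label{half}
\big\|\,[F\otimes\bar G]\,\big\|_{L^2_t}\lesssim\|F_0\|_{L^2}\|G_0\|_{L^2},\qquad\|F\|_{L^8_tL^4_xH}\lesssim\|F_0\|_{L^2}.
\end{equation}
\end{prop}

\begin{proof}
The first two bounds follow from Lemmas \ref{lem:schur} and \ref{lem:fre}. The third is \eqref{L4} applied to $F(t,x)\otimes F(t,x')$.
\end{proof}

\begin{nb}
For scalar waves these bounds are classical: they are Strichartz estimates and the estimate of Ozawa and Tsutsumi \cite{OT} (see also \cite{PV}). We need \eqref{L4} for indefinite $q$ even when $P$ is elliptic. The sublevel sets of an indefinite quadratic form carry a logarithmic loss (compare \cite[Lemma 5]{COS}). The pairings above avoid it by making the phase linear.
\end{nb}

For $f,g\in L^2(\R^2)$ define
$$
N_j(f,g)=\big[\,x_j\mapsto f(x_j,\cdot)\otimes\overline{g(x_j,\cdot)}\,\big],\qquad N(f,g)=\|f\bar g\|_{L^2}+N_1(f,g)+N_2(f,g),
$$
where the tensor is measured in $L^2(\R^2)$. A free solution $e^{itP}f_0$ is a one-dimensional wave in $x_j$ with values in $L^2_{y_j}$. Therefore
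\begin{equation}\label{free}
\|N(e^{itP}f_0,e^{itP}g_0)\|_{L^2(\R)}\lesssim\|f_0\|_{L^2}\|g_0\|_{L^2}.
\end{equation}

\section{Multilinear estimates}

\subsection{Estimates for the mean flow}\label{sec:mean}

Let $[\rho]_{j,p}$ be the seminorm $[\,\cdot\,]$ of the map $x_j\mapsto\rho(x_j,\cdot)\in L^p_{y_j}$. Let $\Y$ be the completion of $\Sc(\R^2)$ in the norm
$$
\|\rho\|_\Y=\|\rho\|_{L^2}+[\rho]_{1,1}+[\rho]_{2,1}.
$$
By Fatou's lemma, $\Y$ is a subspace of $L^2$. Put $\Z_0=C_b^\infty\cap\Y^*$, and let $\Z$ be the closure of $\Z_0$ in $\Y^*$. Note that $\|V\|_{\Y^*}\le\|V\|_{L^2}$. The norm of $\Y$ is translation invariant, so mollification maps $\Y^*$ into $\Z_0$ without increasing norms. Hence $\Z_0$ is norming for $\Y$.

A \emph{simple potential} is a compactly supported step function of $t$ with values in $\Z_0$. Simple potentials are dense in $L^2(\R;\Z)$ and norming for $L^2(\R;\Y)$. We write $\|V\|$ for the norm of a potential in $L^2(\R;\Z)$. Potentials defined on an interval are extended by zero.

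\begin{lem}\label{lem:rank}
For $f,g\in\Sc$ we have $[f\bar g]_{j,1}\le\sqrt2\,N_j(f,g)$. Consequently
\begin{equation}\label{prod}
\|f\bar g\|_\Y\lesssim N(f,g)\lesssim\|f\|_{H^1}\|g\|_{H^1}.
\end{equation}
\end{lem}

\begin{proof}
Let $a,a',b,b'\in L^2(\R)$, and expand $a,a'$ in an orthonormal pair $e_1,e_2$. There are $h_1,h_2\in L^2$ such that
$$
a\otimes\bar b-a'\otimes\overline{b'}=e_1\otimes h_1+e_2\otimes h_2,\qquad a\bar b-a'\overline{b'}=e_1h_1+e_2h_2 .
$$
Hence
$$
\|a\bar b-a'\overline{b'}\|_{L^1}\le\|h_1\|_{L^2}+\|h_2\|_{L^2}\le\sqrt2\,\|a\otimes\bar b-a'\otimes\overline{b'}\|_{L^2}.
$$
Apply this to the restrictions of $f,g$ to the lines $x_j=x+r$ and $x_j=x$. The last inequality in \eqref{prod} follows from the embeddings of $H^1$ in $L^4$, $L^\infty_{x_j}L^2_{y_j}$ and $H^{1/2}_{x_j}L^2_{y_j}$.
\end{proof}

\begin{lem}\label{lem:K}
For $\Theta\in C_b^\infty$ and $\rho\in\Sc$,
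\begin{equation}\label{dual}
\Big|\int\partial_{x_j}\Theta\,\rho\Big|\lesssim[\Theta]_{j,\infty}[\rho]_{j,1}.
\end{equation}
Moreover $[\partial_{y_j}^{-1}\rho]_{j,\infty}\le[\rho]_{j,1}$, and $\K$ extends to a bounded map from $\Y$ to $\Z$.
\end{lem}

\begin{proof}
We drop the index $j$. The identity $\int_0^\infty\sin(rk)(1-\cos rk)r^{-2}dr=k\log2$ gives
$$
\int\partial_x\Theta\,\rho=\frac1{4\log2}\int_0^\infty\!\!\int\big(\Theta(x+r,y)-\Theta(x-r,y)\big)\big(2\rho(x,y)-\rho(x+r,y)-\rho(x-r,y)\big)\,dx\,dy\,\frac{dr}{r^2}.
$$
H\"older's inequality in $y$ and Cauchy--Schwarz in $(x,r)$ prove \eqref{dual}. The remaining claims follow, since $\partial_y^{-1}:L^1\to L^\infty$ has norm one and $\K$ maps $\Sc$ into $C_b^\infty$.
\end{proof}

\subsection{Estimates for the Duhamel term}\label{sec:duh}

The main point of the paper is that \eqref{free} survives one Duhamel iteration with no loss.

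\begin{prop}\label{prop:duh}
Let $W$ be a simple potential, and let $f=e^{itP}f_0$ and $g=e^{itP}g_0$ with $f_0,g_0\in\Sc$. Put
$$
v(t)=-i\int_{-\infty}^te^{i(t-s)P}W(s)g(s)\,ds .
$$
Then
$$
\sup_t\|v(t)\|_{L^2}\lesssim\|W\|\,\|g_0\|_{L^2},\qquad\|N(f,v)\|_{L^2(\R)}\lesssim\|W\|\,\|f_0\|_{L^2}\|g_0\|_{L^2}.
$$
\end{prop}

\begin{proof}
We normalize $\|f_0\|_{L^2}=\|g_0\|_{L^2}=1$.

\textit{Step 1. Reduction to Hilbert--Schmidt potentials.} Let $h$ be a linear combination of functions $\one_{t<t_0}e^{itP}h_0$ with $h_0\in\Sc$. By \eqref{prod},
$$
\Big|\int\ip{Wg}h\,dt\Big|\lesssim\|W\|\,\|N(g,h)\|_{L^2_t}.
$$
The last factor is equivalent to a Hilbert norm of the triple formed by $\bar gh$ and the two tensors $\overline{g(t,x_j,y')}\,h(t,x_j,y_j)$. By the Hahn--Banach and Riesz theorems there are
$$
W_0\in L^2(\R^3),\qquad W_j\in\mathcal X_j:=L^2_t\dot H^{-1/2}_{x_j}L^2_{y_j,y'}\quad(j=1,2),
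$$
with norms $\lesssim\|W\|$, such that, when tested against any such $h$,
$$
Wg=W_0g+\sum_{j=1}^2\int W_j(t,x_j,y_j,y')g(t,x_j,y')\,dy' .
$$
Testing against $\one_{t<t_0}e^{itP}h_0$ determines $v(t_0)$, so we obtain a decomposition $v=v_0+v_1+v_2$. By \eqref{free}, each map $W_j\mapsto v_j(t_0)$ is bounded into $L^2$, uniformly in $t_0$. This proves the first claim. The function $N(f(t),\cdot)$ is lower semicontinuous on $L^2$. It therefore suffices to estimate $N(f,v_j)$ for $W_j$ in a dense subspace.

For $v_0$, \eqref{L4} gives $\|W_0g\|_{L^{4/3}}\lesssim\|W_0\|_{L^2}$. If the time integral defining $v_0$ ran over all of $\R$, the bound would follow from the dual of \eqref{L4} and from \eqref{free}. The Christ--Kiselev lemma \cite{CK} states that an integral operator bounded from $L^p(\R;B)$ to $L^r(\R;B')$, with $p<r$, remains bounded when its kernel is restricted to $s<t$. We apply it with $p=4/3$ and $r=2$.

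\textit{Step 2. A formula for $v_j$, $j=1,2$.} Write $(x,y,\epsilon)=(x_j,y_j,\epsilon_j)$ and $z'=(x',y')$. Let $\gamma(t,z,z')$ solve
$$
(i\partial_t+P_z-P_{z'})\gamma=0,\qquad\gamma(0)=\gamma_0\in\Sc(\R^4),
$$
and consider
\begin{equation}\label{Wgamma}
W_j(t,x,y,y')=2\epsilon\,\partial_x\big(\gamma(t,x,y,x,y')\big).
\end{equation}
Let $a$ and $-b$ be the frequencies of $\gamma$ in $x$ and $x'$. The map $(a,b)\mapsto(k,\tau)=(a-b,a^2-b^2)$ is a bijection from $\{a\ne b\}$ to $\{k\ne0\}$, with Jacobian $2|k|$. For fixed frequencies in $y,y'$, the time frequency of $W_j$ is $-\epsilon\tau$ plus a constant. So the space-time Fourier transform of $W_j$ is a constant times $\operatorname{sgn}(k)\hat\gamma_0$, while $|k|^{-1}dk\,d\tau=2\,da\,db$. It follows that $\gamma_0\mapsto W_j$ extends to a multiple of a unitary map from $L^2(\R^4)$ onto $\mathcal X_j$. We may thus assume \eqref{Wgamma}, with $\|\gamma_0\|_{L^2}=1$.

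Define
\begin{equation}\label{darboux}
G(t,z,x')=\int\gamma(t,z,x',y')g(t,x',y')\,dy',\qquad\tilde v(t,z)=\int_{-\infty}^xG(t,z,x')\,dx' .
\end{equation}
The equations for $\gamma$ and $g$ give
$$
(i\partial_t+P_z)G=\epsilon\,\partial_{x'}\int(\gamma_{x'}g-\gamma g_{x'})\,dy' .
$$
Also $\partial_x^2\tilde v=\int_{-\infty}^xG_{xx}\,dx'+(2G_x+G_{x'})|_{x'=x}$. Hence
$$
(i\partial_t+P)\tilde v=2\epsilon\int\big((\gamma_x+\gamma_{x'})g\big)\big|_{x'=x}\,dy'=\int W_j\,g\,dy' .
$$
This is the equation satisfied by $v_j$. By Cauchy--Schwarz,
\begin{equation}\label{ptw}
|\tilde v(t,z)|\le\|\Gamma(t,z)\|_{L^2},\qquad\Gamma(t,z):=\gamma(t,z,\cdot).
\end{equation}
So $v_j-\tilde v$ is a free solution with $L^2$ norm $O(1)$, and \eqref{free} applies to it. It remains to bound $N(f,\tilde v)$.

\textit{Step 3. The estimate for $\tilde v$.} The function $\Gamma$ is a two-dimensional wave with values in $L^2_{z'}$. By \eqref{ptw} and \eqref{L4}, $\|\bar f\tilde v\|_{L^2(\R^3)}\lesssim1$.

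Fix $n\in\{1,2\}$, possibly equal to $j$, and write $(X,Y)=(x_n,y_n)$ and $x=\kappa X+\kappa'Y$. We have $\tilde v(z)=\ell_x(\Gamma(z))$, where the functional $\ell_s(h)=\int_{x'<s}h(z')g(t,z')\,dz'$ has norm at most one. Suppressing $t$, we write
\begin{align*}
&\overline{f(X+r,Y')}\,\tilde v(X+r,Y)-\overline{f(X,Y')}\,\tilde v(X,Y)\\
&\quad=\ell_{x+\kappa r}\Big(\overline{f(X+r,Y')}\,\Gamma(X+r,Y)-\overline{f(X,Y')}\,\Gamma(X,Y)\Big)+\overline{f(X,Y')}\int_x^{x+\kappa r}G(z,x')\,dx' .
\end{align*}
We must bound both terms in $L^2(r^{-2}dr\,dX\,dY\,dY'\,dt)$. For the first, we apply \eqref{half} to $f$ and $\Gamma$, viewed as one-dimensional waves in $X$.

For the second, we use Hardy's inequality in $r$ and Cauchy--Schwarz in $y'$. Its squared norm is at most a constant times
$$
\iiint\|f(t,X,\cdot)\|_{L^2}^2\,\|\gamma(t,X,\cdot,x',\cdot)\|_{L^2_{Y,y'}}^2\,\|g(t,x',\cdot)\|_{L^2}^2\,dX\,dx'\,dt .
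$$
As functions of $(X,x')$, both $\gamma$ and $f(t,X,\cdot)\otimes g(t,x',\cdot)$ are two-dimensional waves, for the nondegenerate forms $\epsilon_n\xi^2-\epsilon_j\xi'^2$ and $\epsilon_n\xi^2+\epsilon_j\xi'^2$ respectively. By Cauchy--Schwarz and \eqref{L4}, the integral is $O(1)$.
\end{proof}

\subsection{Estimates for the propagator}\label{sec:prop}

For a simple potential $V$, possibly complex, let $U_V(t,s)$ be the propagator of $i\partial_tu+Pu=Vu$. It preserves $\Sc$. We write $U_V=U_V(\cdot,0)$.

\begin{prop}\label{prop:U}
The map $V\mapsto U_V(t,s)$ extends to $L^2(\R;\Z)$. On bounded sets it is bounded and Lipschitz in operator norm, uniformly in $t,s$. The maps
$$
(V,f_0)\mapsto U_Vf_0\in C_b(\R;L^2),\qquad(V,f_0,\bar g_0)\mapsto U_Vf_0\,\overline{U_{\bar V}g_0}\in L^2(\R;\Y)
$$
are holomorphic, and bounded on bounded sets, for $V\in L^2(\R;\Z)$ and $f_0,g_0\in L^2$.
\end{prop}

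\begin{proof}
\textit{Step 1. Boundedness.} Let $V$ be simple. For $J=[s,t]$ put
$$
\omega(J)=\int_J\|V(r)\|_\Z^2\,dr,\qquad\Omega(J)=e^{-itP}U_V(t,s)e^{isP}=I+T_1(J)+T_2(J)+R(J),
$$
where $T_1,T_2$ are the terms of degree one and two in the Dyson series. Proposition \ref{prop:duh}, with $W=\one_JV$, bounds $T_1(J)$. In its notation, $\ip{T_2(J)g_0}{f_0}=-i\int_J\int Vv\bar f$, so together with \eqref{prod} it also bounds $T_2(J)$:
\begin{equation}\label{T12}
\|T_1(J)\|\lesssim\omega(J)^{1/2},\qquad\|T_2(J)\|\lesssim\omega(J).
\end{equation}
We claim that there is $K\geq1$, independent of $V$, such that
\begin{equation}\label{rem}
\|R(J)\|\le K\omega(J)^{3/2}\qquad\text{whenever }\omega(J)\le K^{-2}.
\end{equation}
Since $V$ takes finitely many values, $\int_J\|V\|_{L^\infty}\lesssim_V\omega(J)$. Hence $\|R(J)\|\lesssim_V\omega(J)^3$, and \eqref{rem} holds when $\omega(J)$ is small enough in terms of $V$. By induction, it suffices to deduce \eqref{rem} for $J$ from its validity on two consecutive intervals $J_1,J_2$ with union $J$ and $\omega(J_1)=\omega(J_2)$.

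The identity $\Omega(J)=\Omega(J_2)\Omega(J_1)$ gives
$$
R(J)=R(J_1)+R(J_2)+\big(\Omega(J_2)-I\big)\big(\Omega(J_1)-I\big)-T_1(J_2)T_1(J_1).
$$
The induction hypothesis implies $\|R(J_n)\|\le\omega(J)\le1$. So by \eqref{T12},
$$
\|R(J)\|\le\big(2^{-1/2}K+C_1\big)\omega(J)^{3/2},
$$
with $C_1\ge1$ independent of $K$ and $V$. The choice $K=4C_1$ proves \eqref{rem}.

Consequently $\|\Omega(J)-I\|\le1/2$ when $\omega(J)$ is less than a fixed constant. Splitting the time axis into such intervals, we get $\|U_V(t,s)\|\le2e^{C\|V\|^2}$ for all $t,s$.

\textit{Step 2. The density.} Let $f_0,g_0\in\Sc$, and let $W$ be simple, supported in $[a,b]$, with $\|W\|\le1$. Since $U_{\bar V}(t,0)^*=U_V(0,t)$, Duhamel's formula gives
$$
\iint W\,U_Vf_0\,\overline{U_{\bar V}g_0}\,dz\,dt=i\,\frac{d}{d\lambda}\Big|_{\lambda=0}\ip{U_V(0,b)U_{V+\lambda W}(b,a)U_V(a,0)f_0}{g_0}.
$$
We apply Cauchy's estimate on $|\lambda|=1$ and Step 1. Taking the supremum over $W$,
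$$
\|U_Vf_0\,\overline{U_{\bar V}g_0}\|_{L^2(\R;\Y)}\lesssim e^{C\|V\|^2}\|f_0\|_{L^2}\|g_0\|_{L^2}.
$$

\textit{Step 3. Extension.} All the maps are holomorphic on finite-dimensional spaces of simple potentials and Schwartz data. For the density, this follows from local boundedness and from the holomorphy of its pairings with the norming set of simple potentials. By Cauchy's estimates the maps are Lipschitz on bounded sets, so they extend holomorphically to the completions. The extended density is still the pointwise product, because the products converge in $C_b(\R;L^1)$.
\end{proof}

Several properties pass to the limit from simple potentials. The group law holds, and $U_V(t,s)$ depends only on the restriction of $V$ to the interval between $s$ and $t$. The construction commutes with translations, and $U_V$ is unitary for real $V$. Finally,
\begin{equation}\label{wave}
e^{-itP}U_V(t,0)\ \text{ converges in operator norm as }t\to\pm\infty,
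\end{equation}
because for simple $V$ it is eventually constant.

\begin{defn}\label{def:sol}
A solution of \eqref{eq} on an interval $I\ni0$ is a function $u\in C(I;L^2)$ such that $|u|^2\in L^2_{\rm loc}(I;\Y)$ and $u(t)=U_V(t,0)u_0$, where $V=\K(|u|^2)$.
\end{defn}

\begin{lem}\label{lem:H2}
A function $u\in C(I;H^2)$ is a solution in this sense if and only if it solves \eqref{eq} in the usual sense.
\end{lem}

\begin{proof}
We may take $I$ compact. Approximate $u$ uniformly in $H^2$ by step functions $u_n$ with values in $\Sc$. By \eqref{prod}, $|u_n|^2\to|u|^2$ in $L^2(I;\Y)$. We also have $\|\K(f\bar g)\|_{L^\infty}\lesssim\|f\|_{H^2}\|g\|_{H^2}$, by the embeddings $H^1\subset L^\infty_{x_j}L^2_{y_j}$ and $H^2\subset L^\infty$. So the simple potentials $\K(|u_n|^2)$ converge to $V=\K(|u|^2)$ both in $L^2(I;\Z)$ and uniformly. Hence $U_V$ is the usual propagator of the bounded potential $V$.
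\end{proof}

\subsection{Estimates for the linearized problem}

Let $\Z_\R$ be the space of real elements of $\Z$. Solutions on a compact interval $I$ correspond to the fixed points in $L^2(I;\Z_\R)$ of
$$
\Psi(V,u_0)=\K\big(|U_Vu_0|^2\big).
$$
By Proposition \ref{prop:U} and Lemma \ref{lem:K}, $\Psi$ is real-analytic, and its derivatives are bounded on bounded sets, uniformly in $I$.

\begin{prop}\label{prop:lin}
For every $R>0$ there is $A=A(R)$ with the following property. Let $g_0\in\Sc$ with $\|g_0\|_{L^2}\le R$, and let $L=\partial_V\Psi(0,g_0)$. If $T>0$ is small enough in terms of $g_0$, then $I-L$ is invertible on $L^2([0,T];\Z_\R)$ and $\|(I-L)^{-1}\|\le A$.
\end{prop}

\begin{proof}
Let $T\le1$ and $\theta\in[0,1]$. Let $V$ be a real simple potential on $[0,T]$, and put $E=V-\theta LV$. We denote by $C_*$ constants that may depend on $R$ and on Schwartz seminorms of $g_0$, and we use $O_*$ in the same way. We shall prove
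\begin{equation}\label{goal}
\|V\|^2\le C_R\|E\|\,\|V\|+C_*T^{1/2}\|V\|^2 .
\end{equation}
For small $T$ this gives $\|V\|\le2C_R\|(I-\theta L)V\|$. The proposition then follows by density and the method of continuity in $\theta$.

Put $g=e^{itP}g_0$, and let $w$ solve $(i\partial_t+P)w=Vg$ with $w(0)=0$. Then $w(t)\in\Sc$ and
$$
LV=\K(h+\bar h),\qquad h=\bar gw .
$$
By \eqref{prod}, $\|V(t)g(t)\|_{H^{-1}}\le C_*\|V(t)\|_\Z$. Write $e(t)=\|w(t)\|_{L^2}$. With Proposition \ref{prop:duh}, we obtain on $[0,T]$
\begin{equation}\label{apriori}
\sup e+\|N(g,w)\|_{L^2_t}+\|E\|\lesssim_R\|V\|,\qquad\sup\|w\|_{H^{-1}}+\|e\|_{L^2_t}\le C_*T^{1/2}\|V\|.
\end{equation}

\textit{Step 1. Lower order terms.} Let $\Hw^s=\{f:\langle z\rangle f\in H^s\}$. Since $\|f\|_{L^2_{x_j}L^1_{y_j}}\lesssim\|f\|_{\Hw^0}$, we have
\begin{equation}\label{low}
\|f\|_\Y\lesssim\|f\|_{\Hw^1},\qquad|\ip{\K f}{f'}|\lesssim\min\big(\|f\|_{\Hw^1}\|f'\|_{\Hw^0},\,\|f\|_{\Hw^0}\|f'\|_{\Hw^1}\big).
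\end{equation}
The second bound also holds for each term of $\K$.

We use the following standard facts. A Fourier multiplier with symbol in $S^k_{1,0}$ maps $\Hw^{s+k}$ to $\Hw^s$, and it commutes with $\K$ on $\Sc$. If $\chi\in S^0_{1,0}$, the commutator $[\chi(D),b]$ maps $L^2$ to $H^1$ when $b\in C_b^\infty$, and to $\Hw^1$ when $b\in\Sc$. For $|\chi|\le1$ and $p\in C_b^\infty$, we also have
\begin{equation}\label{module}
N_j(g,\chi(D)f)\le N_j(g,f)+C_*\|f\|_{L^2},\qquad N_j(g,pf)\le\|p\|_{L^\infty}N_j(g,f)+C_*C_p\|f\|_{L^2}.
\end{equation}
The first follows by commuting $\chi(D)$ with $\overline{g(t,x_j,y')}$ for each $y'$. The second follows from the definition of $[\,\cdot\,]$, because the increments of $p$ are $O(\min(1,|r|))$.

\textit{Step 2. Localization in frequency.} Let $(\xi_j,\eta_j)$ be the coordinates of the frequency $\zeta$ dual to $(x_j,y_j)$. The symbol of $\K$ is singular only on the two distinct lines $\eta_j=0$. For $\nu=(j,s)$ with $s=\pm1$, choose $\chi_\nu\in S^0_{1,0}$ with $0\le\chi_\nu\le1$ and
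$$
\operatorname{supp}\chi_\nu\subset\{s\xi_j\ge1,\ |\eta_j|\le2\kappa|\xi_j|\},\qquad\chi_\nu=1\ \text{ on }\{s\xi_j\ge2,\ |\eta_j|\le\kappa|\xi_j|\}.
$$
If $\kappa$ is small, the four supports are disjoint. On the support of $\chi_\nu$, the symbol of $P$ has size $|\zeta|^2$, and the symbol of $\K-c_j\partial_{x_j}\partial_{y_j}^{-1}$ is bounded. On the support of $1-\sum\chi_\nu$, the symbol of $\K$ is bounded outside a compact set.

Put $w_\nu=\chi_\nu(D)w$. In $\K h$, we estimate the parts with bounded symbol in $L^2$, and the compact frequency region by \eqref{low} and Lemma \ref{lem:K}. In the remaining parts, $\chi_\nu(D)h-\bar gw_\nu$ is $O_*(e)$ in $\Hw^1$, and Lemmas \ref{lem:rank} and \ref{lem:K} apply to $\bar gw_\nu$. This gives
\begin{equation}\label{LV}
\|LV(t)\|_\Z\lesssim\sum_{\nu=(j,s)}N_j(g,w_\nu)+C_*e .
\end{equation}

\textit{Step 3. A weighted energy estimate.} Fix $\nu=(j,s)$. Drop $j$ from the coordinates and write $\chi=\chi_\nu(D)$. For a constant $\lambda>0$ to be chosen, set
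$$
a(t,x)=\int_{-\infty}^x\|g(t,x',\cdot)\|_{L^2}^2\,dx'\in[0,R^2],\qquad p=e^{-\epsilon s\lambda a/2},\qquad v=pw_\nu,\qquad Q=\chi p^2\chi .
$$
The equation $(i\partial_t+P)w_\nu=\chi(Vg)$ yields
$$
\frac d{dt}\|v\|_{L^2}^2=-2s\lambda\int\partial_xa\,\operatorname{Im}(\bar v\,\partial_xv)+2\operatorname{Im}\ip V{\bar gQw}+O_*(e^2).
$$
Let $F(x,y,y')=\overline{g(x,y')}\,v(x,y)$. The first integral equals $\int\xi|\hat F|^2+O_*(e^2)$. Now $F$ differs from $\chi(\overline{g(x,y')}\,pw)$ by $O_*(e)$ in $L^2_{y'}H^1_z$, and the latter function has frequencies in $s\xi\ge1$. Thus $s\int\xi|\hat F|^2=\int|\xi||\hat F|^2+O_*(e^2)$. For an absolute constant $c>0$, we obtain
\begin{equation}\label{energy}
\frac d{dt}\|v\|_{L^2}^2+c\lambda N_j(g,v)^2\le2\operatorname{Im}\ip{E+\theta\K h+\theta\K\bar h}{\bar gQw}+C_*e^2 .
\end{equation}
We treat the three terms on the right in turn.

\smallskip
\noindent\textbf{Term A.} By \eqref{prod} and \eqref{module},
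$$
|\ip E{\bar gQw}|\le\|E(t)\|_\Z\big(Ce^{\lambda R^2}N(g,w)+C_*e(t)\big).
$$

\noindent\textbf{Term B.} The functions $\bar gQw-\chi(p\bar gv)$ and $\chi h-\bar gw_\nu$ are $O_*(e)$ in $\Hw^1$. Using \eqref{low} and Step 2, and then the fact that $p$ is independent of $y$, we find
$$
\ip{\K h}{\bar gQw}=c_j\ip{\partial_x\partial_y^{-1}(\bar gw_\nu)}{p\bar gv}+O_*(e^2)=c_j\ip{\partial_x\partial_y^{-1}(\bar gv)}{\bar gv}+O_*(e^2).
$$
By Lemmas \ref{lem:rank} and \ref{lem:K}, the main term has modulus at most $C_2N_j(g,v)^2$, where $C_2$ depends only on the equation. We fix $\lambda$ by $c\lambda=2C_2+1$.

\smallskip
\noindent\textbf{Term C.} This term is nonresonant, and we integrate by parts in time. With $h'=\bar gp^2w$,
$$
\ip{\K\bar h}{\bar gQw}=\ip{\K\bar h}{\chi^2h'}+O_*(e^2).
$$
Both $(i\partial_t+P)h$ and $(i\partial_t+P)h'$ are $O_*(\|V(t)\|_\Z+e)$ in $\Hw^{-1}$. The multiplier $\mu=P^{-1}\chi^2$ has order $-2$. Placing it on the factor that lies in $\Hw^{-1}$ and using \eqref{low}, we get
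$$
\frac d{dt}\ip{\K\bar h}{\mu h'}=-2i\ip{\K\bar h}{\chi^2h'}+O_*\big(e\,\|V(t)\|_\Z+e^2\big),\qquad|\ip{\K\bar h}{\mu h'}|\le C_*e\,\|w\|_{H^{-1}}.
$$
By \eqref{apriori}, the integral of Term C over $[0,T]$ is $O_*(T^{1/2}\|V\|^2)$.

\smallskip
We now integrate \eqref{energy}, using $v(0)=0$ and \eqref{apriori}:
$$
\int_0^TN_j(g,v)^2\,dt\le C_R\|E\|\,\|V\|+C_*T^{1/2}\|V\|^2 .
$$
By \eqref{module} applied to $p^{-1}$, the same bound holds with $w_\nu$ in place of $v$. By \eqref{LV}, it holds for $\|LV\|^2$. Since $\|V\|\le\|E\|+\|LV\|$ and $\|E\|\lesssim_R\|V\|$, this proves \eqref{goal}.
\end{proof}

\section{Proofs of the main results}

\subsection{The general system}

\begin{proof}[Proof of Theorem \ref{thm:local}]
By the symmetry $u(t)\mapsto\bar u(-t)$, we consider positive times only. Let $R=\|u_0\|_{L^2}+2$ and $A=A(R)$. There are $0<r'\le r<1$, depending only on $R$, such that on any time interval
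$$
\|\partial_V\Psi(V,f_0)-\partial_V\Psi(0,g_0)\|\le\frac1{2A},\qquad\|\Psi(0,f_0)-\Psi(0,g_0)\|\le\frac r{4A},
$$
whenever $\|V\|\le r$, $\|g_0\|_{L^2}\le R$ and $\|f_0-g_0\|_{L^2}<r'$.

Choose $g_0\in\Sc$ with $\|u_0-g_0\|_{L^2}<r'$. Take $T$ so small that Proposition \ref{prop:lin} applies and $\|\Psi(0,g_0)\|_{L^2([0,T];\Z)}\le r/(4A)$. For $\|f_0-g_0\|_{L^2}<r'$, the map
$$
V\mapsto(I-L)^{-1}\big(\Psi(V,f_0)-LV\big)
$$
sends the closed ball of radius $r$ in $L^2([0,T];\Z_\R)$ to itself and has Lipschitz constant at most $1/2$. Its fixed point gives a solution, which depends analytically on $f_0$ by the implicit function theorem. The same argument applies to all smaller $T$. The potential of any solution lies in this ball on a sufficiently short interval, so solutions are unique.

The existence time is uniform near each datum, hence on compact subsets of $L^2$. The group law then gives a maximal solution and statement 2. It also shows that, if $T_+<\infty$, then $u(t)$ has no limit in $L^2$ as $t\to T_+$. By Proposition \ref{prop:U} such a limit exists when $|u|^2\in L^2((0,T_+);\Y)$. Together with the unitarity of $U_V$, this proves statement 1.

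If $u_0\in H^n$, the map $a\mapsto u_0(\cdot+a)$ is $C^n$ from $\R^2$ to $L^2$. The solution map is analytic and commutes with translations, so $a\mapsto u(\cdot,\cdot+a)$ is $C^n$ into $C(I;L^2)$. Thus $u\in C(I;H^n)$, and the chain rule gives continuous dependence in $H^n$. Lemma \ref{lem:H2} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:small}]
On the unit ball of $L^2(\R;\Z_\R)$, both $\Psi(\cdot,u_0)$ and its derivative are $O(\|u_0\|_{L^2}^2)$. For small $u_0$ there is therefore a fixed point $V$, and $u=U_Vu_0$ is a global solution. The bound for $|u|^2$ follows from Proposition \ref{prop:U}, and \eqref{scat} follows from \eqref{wave}.
\end{proof}

\subsection{The DS-I equation}\label{sec:DSI}

Here $(x_1,y_1)=(x,y)$ and $(x_2,y_2)=(y,x)$. We identify $F\in L^2(\R^2)$ with the Hilbert--Schmidt operator on $L^2(\R)$ that has kernel $F$. Let $\mathcal O=L^2(\R^2)$ if $\sigma=1$, and $\mathcal O=\{\|F\|_{\rm op}<1\}$ if $\sigma=-1$. For $F\in\mathcal O$ put
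$$
\kappa(F)=\|F\|_{L^2}+\|(I+\sigma F^*F)^{-1}\|_{\rm op}.
$$
The flow $e^{it\Delta}$ multiplies $F$ on both sides by unitary operators, so it preserves $\mathcal O$ and $\kappa$.

Let $\Pi_x$ be multiplication by $\one_{(-\infty,x)}$. For $(x,y)\in\R^2$, set
$$
G=\Pi_xF\Pi_y,\qquad B=\Pi_y(I+\sigma G^*G)^{-1}\Pi_y,\qquad S=BG^*,\qquad r_x=\overline{F(x,\cdot)},\qquad k_y=F(\cdot,y).
$$
The norms of $B$ and $S$ are bounded in terms of $\kappa(F)$. Define
$$
\D(F)(x,y)=F(x,y)-\sigma\ip{Sk_y}{r_x}.
$$
We write $\alpha(x)=\|r_x\|_{L^2}$ and $\beta(y)=\|k_y\|_{L^2}$, so that $|\ip{Sk_y}{r_x}|\le\|S\|\alpha(x)\beta(y)$. Since $S$ is real-analytic in $F$, uniformly in $(x,y)$, the map $\D:\mathcal O\to L^2$ is real-analytic. It commutes with translations.

The next lemma is an instance of the dressing method of \cite{ZS}.

\begin{lem}\label{lem:dress}
Let $F_0\in\mathcal O\cap\Sc$ and $F(t)=e^{it\Delta}F_0$. Then $u(t)=\D(F(t))$ belongs to $C^1(\R;H^n)$ for all $n$, solves \eqref{DSI}, and satisfies
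\begin{equation}\label{theta}
\partial_y^{-1}|u|^2=\ip{Br_x}{r_x},\qquad\partial_x^{-1}|u|^2=\ip{\Pi_x(I+\sigma GG^*)^{-1}\Pi_xk_y}{k_y}.
\end{equation}
\end{lem}

\begin{proof}
The regularity follows from the smoothness of $\D$ and its commutation with translations. Let $\tilde F$ have kernel $F(t,x+s,y+s')$, and put
$$
\mathbb F=\begin{pmatrix}0&\tilde F\\-\sigma\tilde F^*&0\end{pmatrix},\qquad
\mathbb M=\mathbb F(I-\Pi_0\mathbb F)^{-1}=\mathbb F+\mathbb F\Pi_0(I-\Pi_0\mathbb F\Pi_0)^{-1}\Pi_0\mathbb F .
$$
The kernel $\mathbb M(s,s')$ is a Schwartz $2\times2$ matrix that depends smoothly on $(t,x,y)$. Denote its entries by $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$, and derivatives in $s,s'$ by the subscripts $1,2$. Inverting the block matrix shows that, at $s=s'=0$, we have $b=u$ and $c=-\sigma\bar u$, while $-\sigma a$ and $-\sigma d$ are the right-hand sides in \eqref{theta}.

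Let $E_x=\operatorname{diag}(1,0)$, $E_y=\operatorname{diag}(0,1)$ and $J=E_x-E_y$. Then
$$
\partial_x\mathbb F=[E_x\partial,\mathbb F],\qquad\partial_y\mathbb F=[E_y\partial,\mathbb F],\qquad i\partial_t\mathbb F=-[J\partial^2,\mathbb F].
$$
A variation $[A,\mathbb F]$ of $\mathbb F$ changes $\mathbb M$ by
$$
(I+\mathbb M\Pi_0)[A,\mathbb F](I+\Pi_0\mathbb M)=[A,\mathbb M]+\mathbb M\Pi_0(A\mathbb M)-(\mathbb MA)\Pi_0\mathbb M .
$$
Integrating by parts on $(-\infty,0)$, we obtain
\begin{align*}
\partial_x\mathbb M&=E_x\mathbb M_1+\mathbb M_2E_x+\mathbb M(s,0)E_x\mathbb M(0,s'),\qquad\text{and likewise for }y,\\
i\partial_t\mathbb M&=-J\mathbb M_{11}+\mathbb M_{22}J+\mathbb M_2(s,0)J\mathbb M(0,s')-\mathbb M(s,0)J\mathbb M_1(0,s').
\end{align*}
At $s=s'=0$, these identities and their derivatives in $s,s'$ give
\begin{gather*}
\partial_xb=b_1+ab,\qquad\partial_xb_1=b_{11}+a_1b,\qquad\partial_xa=a_1+a_2+a^2,\\
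\partial_yb=b_2+bd,\qquad\partial_yb_2=b_{22}+bd_2,\qquad\partial_yd=d_1+d_2+d^2,\\
i\partial_tb=-b_{11}-b_{22}+a_2b-b_2d-ab_1+bd_1,\qquad\partial_ya=\partial_xd=bc=-\sigma|u|^2 .
\end{gather*}
Since $a\to0$ as $y\to-\infty$ and $d\to0$ as $x\to-\infty$, the last relation proves \eqref{theta}. The others combine into $i\partial_tb+\Delta b=2b(\partial_xa+\partial_yd)$, which is \eqref{DSI}.
\end{proof}

\begin{lem}\label{lem:onto}
The map $\D:\mathcal O\to L^2(\R^2)$ is onto.
\end{lem}

\begin{proof}
For $F\in\mathcal O\cap\Sc$, let $y\to\infty$ in \eqref{theta}. Since $F^*\Pi_xF=\int_{-\infty}^x\ip\cdot{r_{x'}}r_{x'}\,dx'$, we get
$$
\int|\D(F)|^2dy=\sigma\,\partial_x\log\det(I+\sigma F^*\Pi_xF).
$$
Hence $\|\D(F)\|_{L^2}^2=\sigma\log\det(I+\sigma F^*F)$, and by continuity this holds on all of $\mathcal O$. Writing the determinant in terms of singular values, we see that $\kappa(F)\le2\exp\|\D(F)\|_{L^2}^2$.

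Next, $S=\Pi_yS\Pi_x$, and $S$ depends on $F$ only through $G$. So the differential of $\D$ satisfies
$$
|d\D(F)h-h|(x,y)\lesssim_{\kappa(F)}\alpha(x)\|\Pi_xh(\cdot,y)\|_{L^2}+\beta(y)\|\Pi_yh(x,\cdot)\|_{L^2}+\alpha(x)\beta(y)\|\Pi_xh\Pi_y\|_{L^2}.
$$
Let $\varrho_\alpha(x)=\exp(-\lambda\int_{-\infty}^x\alpha^2)$, and define $\varrho_\beta(y)$ in the same way. For $f\ge0$, Fubini's theorem gives
$$
\int\varrho_\alpha(x)\alpha(x)^2\int_{-\infty}^xf(x')\,dx'\,dx\le\frac1\lambda\int\varrho_\alpha f .
$$
If $\lambda$ is large in terms of $\kappa(F)$, it follows that $d\D(F)-I$ has norm at most $1/2$ on $L^2(\varrho_\alpha\varrho_\beta\,dx\,dy)$. Thus $d\D(F)$ is invertible on $L^2$, with a bound that depends only on $\kappa(F)$.

Given $u_0\in L^2$, solve $F'(\theta)=d\D(F(\theta))^{-1}u_0$ with $F(0)=0$. Then $\D(F(\theta))=\theta u_0$, so $\kappa(F(\theta))$ and $\|F'(\theta)\|_{L^2}$ stay bounded for $\theta\le1$. The solution therefore continues in $\mathcal O$ up to $\theta=1$.
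\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:DSI}]
First let $u$ be as in Lemma \ref{lem:dress}, and put $\Theta=\partial_y^{-1}|u|^2=\ip{Br_x}{r_x}$. Constants may now depend on $\kappa(F_0)$. By the resolvent identity, $B$ changes by $O(|\int_x^{x'}\alpha^2|)$ in operator norm when $x$ is replaced by $x'$. An operator of rank two has trace norm at most $\sqrt2$ times its Hilbert--Schmidt norm. Hence
$$
\sup_y|\Theta(x',y)-\Theta(x,y)|\lesssim\|r_{x'}\otimes\bar r_{x'}-r_x\otimes\bar r_x\|_{L^2}+\alpha(x)^2\Big|\int_x^{x'}\alpha^2\Big| .
$$
By \eqref{dual} and Hardy's inequality,
$$
\|\partial_x\Theta(t)\|_\Z\lesssim N_1(F(t),F(t))+\|F(t)\|_{L^4_xL^2_y}^4 .
$$
The right-hand side lies in $L^2(\R)$ by \eqref{half}. The other term of $\K$ is symmetric to this one, so
\begin{equation}\label{global}
\|\K(|u|^2)\|_{L^2(\R;\Z)}\le C(\kappa(F_0)).
\end{equation}

Now let $u_0\in L^2$. By Lemma \ref{lem:onto}, $u_0=\D(F_0)$ for some $F_0\in\mathcal O$. Approximate $F_0$ by $F_n\in\mathcal O\cap\Sc$. By Lemmas \ref{lem:dress} and \ref{lem:H2}, the functions $\D(e^{it\Delta}F_n)$ are global solutions. By continuous dependence, the maximal solution with datum $u_0$ equals $\D(e^{it\Delta}F_0)$ on its interval of existence. This expression has a limit in $L^2$ at every finite time, so the solution is global.

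Statement 2 of Theorem \ref{thm:local} lets us pass to the limit in \eqref{global} on each compact interval. Thus $V=\K(|u|^2)$ belongs to $L^2(\R;\Z)$. Proposition \ref{prop:U} gives $|u|^2\in L^2(\R;\Y)$, and \eqref{wave} gives \eqref{scat}.
\end{proof}

\end{document}
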